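\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem~\ref{main}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\II}{\mathrm{II}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\gauss}{\mathcal{G}}
\newcommand{\lwp}{\ell_{\mathrm{WP}}}

\begin{document}

\title[Volumes of fibered 3-manifolds]{Minimal surfaces and the volumes of \\
3-manifolds which fiber over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston proved that the mapping torus of a pseudo-Anosov homeomorphism of a
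surface $S$ is hyperbolic of finite volume. We show (\ref{main}) that this
volume is less than $3.039\,|\chi(S)|\log\lambda$, where $\lambda$ is the
stretch factor, and (\ref{example}) that the statement becomes false with
$3.033$ in place of $3.039$. The best constant in the Kojima--McShane
inequality is thus determined to within $0.2\%$. The proof rests on an estimate
(\ref{bending}) for the total principal curvature of a closed minimal surface
in a hyperbolic three-manifold.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $S$ be a compact connected surface of negative Euler characteristic, and
let $\phi$ be a pseudo-Anosov homeomorphism of $S$. By Thurston's theorem
\cite{Th}, the interior of the mapping torus $M_\phi$ has a complete hyperbolic
structure of finite volume. Our purpose is to determine, almost exactly, how
large this volume can be in terms of the dynamics of $\phi$.

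\begin{theorem}[Entropy bounds volume]\label{main}
Let $S$ be a compact connected surface with $\chi(S)<0$, possibly
non-orientable and possibly with boundary. If $\phi\colon S\to S$ is
pseudo-Anosov with stretch factor $\lambda$, then
$$\vol(M_\phi)<3.039\,|\chi(S)|\log\lambda .$$
\end{theorem}

There is very little room left in the constant.

\begin{theorem}[Nearly extremal bundle]\label{example}
There is a pseudo-Anosov homeomorphism $\phi$ of a closed oriented surface $S$
for which
$$\vol(M_\phi)>3.033\,|\chi(S)|\log\lambda .$$
\end{theorem}

Write $C_*$ for the supremum of $\vol(M_\phi)/(|\chi(S)|\log\lambda)$ over all
$S$ and $\phi$. The two theorems say that $C_*=3.03\ldots$. We have not been
able to find $C_*$ exactly. We conjecture that it is attained by the example,
whose ratio is approximately $3.0337$.

The ratio of volume to entropy was studied by Kin, Kojima and Takasawa
\cite{KKT}. Kojima and McShane \cite{KM} used the renormalized volume of
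quasi-Fuchsian manifolds to prove that $C_*\le3\pi$. They, and also Brock and
Bromberg \cite{BB}, obtained a companion inequality for the Weil--Petersson
translation length. Rudd \cite{Rudd} has recently improved the constant in the
Weil--Petersson inequality for closed surfaces, and has deduced an improved
entropy bound by the Cauchy--Schwarz inequality. He compares $M_\phi$ with a
metric of scalar curvature $-6$ whose fibers are intrinsically hyperbolic
minimal surfaces. His is the closest earlier work, and the use of scalar
curvature in this problem is due to him.

For fibers of constant curvature, the estimate by Cauchy--Schwarz gives at best
the constant $\pi$; see the remark in \S\ref{gauss section}. Moreover, no
improvement of the Weil--Petersson constant could give Theorem~\ref{main} by
that route (Proposition~\ref{wp}).

We let the curvature of the fibers vary. The best metric for a fiber turns out
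to satisfy the Gauss equation of a minimal surface in a hyperbolic
three-manifold, and the volume is then controlled by the integral of the
principal curvature $k\ge0$ of that surface. The Gauss--Bonnet theorem gives
$\int k\,dA\le\pi|\chi|$, with equality only if $k\equiv1$. But $k$ is the
norm of a holomorphic quadratic differential, so it has $2|\chi|$ zeros. The
heart of the paper is to show that each zero costs at least as much as it does
in a rotationally symmetric model. As a by-product, every closed minimal surface
$\Sigma$ immersed in a hyperbolic three-manifold satisfies
$$\int_\Sigma k\,dA<3.039\,|\chi(\Sigma)| .$$
The principle that zeros keep a holomorphic section a definite distance from
having constant norm appears in Hedenmalm's work on geometric zero packing
\cite{Hed}. The replacement of a Voronoi cell by a round disk is familiar in
physics as the Wigner--Seitz approximation; here it yields an inequality.

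In \S\ref{scalar section} we bound the volume by a quantity which can be
computed one fiber at a time, and in \S\ref{gauss section} we relate this
quantity to the Gauss equation. The model is constructed in
\S\ref{model section}, and the key estimate, Theorem~\ref{bending}, is proven
in \S\ref{bending section}. Theorem~\ref{main} follows in
\S\ref{volume section}, and \S\ref{example section} is devoted to the example.
We use, and do not reprove, Thurston's existence theorem and Perelman's volume
comparison.

\section{Volume and scalar curvature}\label{scalar section}

Until \S\ref{volume section}, the surface $S$ is closed and oriented,
$\chi=\chi(S)<0$, and $\phi$ preserves orientation. We need the following fact.

\begin{theorem}[Hyperbolic metrics have least volume; Perelman]\label{perelman}
Let $M$ be a closed orientable hyperbolic three-manifold. Every conformal class
on $M$ contains a metric of scalar curvature $-6$, and every such metric has
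volume at least $\vol(M)$.
\end{theorem}

The first assertion is the negative case of the Yamabe problem \cite{Tru},
which applies because $M$ has no metric of non-negative scalar curvature
\cite{GL}. The second comes from the Ricci flow \cite{Per}; see
\cite[\S93]{KL} and \cite{AST}.

Let $X$ be a point of the Teichm\"uller space of $S$. A tangent vector $\xi$ at
$X$ is represented by a Beltrami differential $\mu$, which describes the
deformation $|dz+\epsilon\mu\,d\bar z|^2$. It is determined by its pairings
$$\langle q,\xi\rangle=\re\int_X q(z)\mu(z)\,dx\,dy$$
with the holomorphic quadratic differentials $q=q(z)\,dz^2$. Two smooth
Beltrami differentials represent the same vector exactly when they differ by
$\bar\partial U$ for a smooth vector field $U$.

A \emph{triple} for $\xi$ consists of a smooth conformal metric $g$ on $X$, a
smooth function $N>0$, and a smooth Beltrami differential $\mu$ representing
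$\xi$. Its \emph{cost} is
$$\int_X\Bigl(\frac{P_+}{3}\Bigr)^{3/2}N\,dA_g,\qquad\text{where}\quad
P=\frac{\Delta_gN}{N}-K_g+\frac{|\mu|^2}{N^2}.$$
Here $K_g$ is the Gaussian curvature and $P_+=\max(P,0)$.

\begin{proposition}[Cost bounds volume]\label{cost}
Let $X_t$ be a smooth path in Teichm\"uller space with
$X_{t+\tau}=\phi\cdot X_t$, where $\tau>0$ and $\phi$ is pseudo-Anosov. Suppose
that each velocity vector of the path has a triple of cost at most $c$. Then
$\vol(M_\phi)\le c\tau$.
\end{proposition}

\begin{proof}[Proof of \ref{cost}]
Pull back the universal curve along the path and divide by $\phi$. This
presents $M=M_\phi$ as a smooth family of Riemann surfaces
$t\colon M\to\reals/\tau\integers$. Consider data $(g,N,T)$ on $M$, where $g$
is a smooth family of conformal metrics on the fibers, $N$ is a positive
function, and $T$ is a vector field with $dt(T)=1$. The flow of $T$ deforms the
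conformal structure of each fiber by a Beltrami differential $\mu$ representing
the velocity of $X_t$. So the data give a triple on each fiber. We claim that
\begin{equation}\label{integrated cost}
\vol(M)\le\int_0^\tau\!\!\int_{X_t}(P_+/3)^{3/2}\,N\,dA_g\,dt .
\end{equation}

Let $G$ be the metric on $M$ which restricts to $g$ on the fibers, and in which
$T$ is normal to the fibers and has length $N$. Its volume element is
$dV=N\,dA_g\,dt$. Let $\nu=T/N$, and let $\II$ and $H$ be the second
fundamental form of the fibers and its trace. The trace-free part of $\II$ has
eigenvalues $\pm|\mu|/N$. We have the standard identities
\begin{gather*}
\Scal_G=2K_g+2\Ric(\nu,\nu)+|\II|^2-H^2,\\
\operatorname{div}\bigl(\nabla_\nu\nu-(\operatorname{div}\nu)\nu\bigr)
=\Ric(\nu,\nu)+|\II|^2-H^2 .
\end{gather*}
Since $H^2-|\II|^2=H^2/2-2|\mu|^2/N^2$, they give
$$\int_M\Scal_G\,dV=\int_M(2K_g+H^2-|\II|^2)\,dV
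\ge2\iint\Bigl(NK_g-\frac{|\mu|^2}N\Bigr)dA_g\,dt .$$

Choose $u>0$ so that $u^4G$ has scalar curvature $-6$, and let
$V'=\int u^6\,dV$ be its volume. This metric comes from the data
$(u^4g,u^2N,T)$, which have the same $\mu$. Applying the last inequality to
these data, we get
$$-6V'\ge2\iint u^2\Bigl(NK_g-2N\Delta_g\log u-\frac{|\mu|^2}N\Bigr)dA_g\,dt .$$
On each fiber,
$-2\int Nu^2\Delta_g\log u=\int\bigl(4N|\nabla u|^2-u^2\Delta_gN\bigr)$.
Therefore
$$3V'\le\int_MPu^2\,dV\le\Bigl(\int_MP_+^{3/2}\,dV\Bigr)^{2/3}(V')^{1/3}.$$
As $\vol(M)\le V'$ by \ref{perelman}, this proves \eqref{integrated cost}.

Now fix $c'>c$. Adding to $T$ a field $U$ tangent to the fibers changes $\mu$
by $\bar\partial U$. Hence any triple for the velocity at one time is induced
by some data on $M$. For fixed data the cost is continuous in $t$. By
compactness we can divide the circle into finitely many intervals $I_j$, and
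find data $(g_j,N_j,T_j)$ on $M$ whose cost is less than $c'$ over $I_j$.

Use these data over $I_j$, except within $\epsilon$ of the endpoints. There,
pass from one set of data to the next by a convex combination whose coefficient
is a smooth function of $t$. The derivative of this coefficient does not enter
the cost: $K_g$ and $\Delta_gN$ are computed within a fiber, and $\mu$, which
does not depend on the conformal factor of $g$, is the corresponding convex
combination of $\mu_j$ and $\mu_{j+1}$. The cost in the transition regions is
therefore bounded independently of $\epsilon$. Letting $\epsilon\to0$ in
\eqref{integrated cost} gives $\vol(M)\le c'\tau$.
\end{proof}

\section{The Gauss equation}\label{gauss section}

For a conformal metric $g=\rho\,|dz|^2$ on $X$, write $|q|_g=|q(z)|/\rho$. The
integral $\int_X|q|=\int_X|q|_g\,dA_g$ does not depend on $g$. We call a
holomorphic quadratic differential $q$ \emph{admissible} if there is a smooth
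conformal metric $g$ with
\begin{equation}\label{gauss inequality}
K_g\le-1-|q|_g^2 .
\end{equation}
Equality is the Gauss equation for a minimal surface in a hyperbolic
three-manifold with second fundamental form $\re q$, whose principal
curvatures are $\pm|q|_g$. If $h$ is the hyperbolic metric of $X$ and
$g=e^{2w}h$, then \eqref{gauss inequality} reads
$$\gauss(q,w):=\Delta_hw+1-e^{2w}-|q|_h^2e^{-2w}\ge0 .$$

Uhlenbeck \cite{Uhl} showed that along a ray of differentials the stable
solutions of $\gauss=0$ end at a surface with a positive Jacobi field. We will
use such a Jacobi field as the function $N$.

\begin{proposition}[Minimal surfaces give triples]\label{duality}
Every non-zero tangent vector $\xi$ at $X$ has a triple whose cost is
$$m=\sup\{\langle q,\xi\rangle: q\text{ is admissible}\}.$$
\end{proposition}

\begin{proof}[Proof of \ref{duality}]
Norms, integrals and Laplacians refer to $h$ unless otherwise marked. Put
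$a_h=\area(h)$ and $V=|q|^2e^{-2w}$. If $\gauss(q,w)\ge0$, then $w\le0$ by the
maximum principle, and $\int V\le a_h$ by integration. So the admissible
differentials form a bounded set. Taking $e^{2w}=1/2$, we see that this set
contains a neighborhood of $0$. Hence $0<m<\infty$.

We first show that $m$ is attained, by an estimate of the type used in
\cite{CR}. Let $q$ be admissible. Since $0$ is a supersolution, the method of
sub- and supersolutions gives a largest solution $w$ of $\gauss(q,w)=0$ between
a given subsolution and $0$. The derivative of $\gauss$ with respect to $w$ is
$-L$, where
$$L=-\Delta+2e^{2w}-2V .$$
If the lowest eigenvalue of $L$ were negative, we could add to $w$ a small
multiple of a positive eigenfunction and get a larger subsolution, hence a
larger solution. So $L\ge0$. Testing this on $e^{-w}$ gives
$$2\int Ve^{-2w}\le2a_h+\int e^{-2w}|\nabla w|^2
=2a_h+\frac12\int e^{-2w}\Delta w\le\frac52a_h+\frac12\int Ve^{-2w}.$$
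Thus $\int V^2\le\frac53a_h\max|q|^2$, and $\Delta w$ is uniformly bounded in
$L^2$. It follows that $w$ minus its mean is bounded in a H\"older norm. Along
a sequence with $\langle q,\xi\rangle\to m$ the mean is bounded too, because
$w\le0$, $\int V\le a_h$, and $q$ stays away from $0$. By elliptic regularity a
subsequence converges smoothly to a pair $(q,w)$ with
$$\gauss(q,w)=0,\qquad L\ge0,\qquad\langle q,\xi\rangle=m .$$

For a holomorphic quadratic differential $p$, let $E_p=e^{-2w}\re(p,q)_h$,
where $(\ ,\ )_h$ is the pointwise Hermitian product. Suppose that there is a
smooth function $v$ with
\begin{equation}\label{variation}
-Lv-2E_p>0\quad\text{everywhere.}
\end{equation}
Then $\gauss(q+\epsilon p,w+\epsilon v)>0$ for small $\epsilon>0$, and so
$\langle p,\xi\rangle\le0$. If $L$ were invertible we could arrange
\eqref{variation} for $p=q$, contradicting $m>0$. Hence the lowest eigenvalue
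of $L$ is zero, and its kernel is spanned by a function $N>0$.

If $\int NE_p<0$, there is a constant $\delta>0$ for which $\delta+2E_p$ is
orthogonal to $N$. We can then solve $-Lv=\delta+2E_p$, so
$\langle p,\xi\rangle\le0$. Consequently the non-zero real linear functional
$p\mapsto\langle p,\xi\rangle$ is a positive multiple of $p\mapsto\int NE_p$.
Scale $N$ so that the two are equal. With $g=e^{2w}h=\rho\,|dz|^2$, this says
that $\mu=N\,\overline{q(z)}/\rho$ represents $\xi$.

Put $k=|q|_g$. For the triple $(g,N,\mu)$ we have
$$K_g=-1-k^2,\qquad\Delta_gN=2(1-k^2)N,\qquad|\mu|=Nk,$$
so that $P\equiv3$. Integrating the middle equation, we find that the cost is
\[
\int N\,dA_g=\int Nk^2\,dA_g=\langle q,\xi\rangle=m .\qedhere
\]
\end{proof}

\begin{remark}
Since $2k\le1+k^2$, the Gauss--Bonnet theorem gives $\int|q|\le\pi|\chi|$ for
every admissible $q$. This would already give Theorem~\ref{main} with the
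constant $\pi$. The same constant arises from fibers of constant curvature
$-\kappa$, with $0<\kappa<3$. Indeed, if $P\equiv3$ then
$(3-\kappa)\int N^2\le\int|\mu|^2$. When $|\mu|^2$ has mean at most $1$,
Cauchy--Schwarz bounds the cost by $2\pi|\chi|/(\kappa\sqrt{3-\kappa})$. The
least value of this expression is $\pi|\chi|$, at $\kappa=2$.
\end{remark}

\section{A model for a simple zero}\label{model section}

Away from the zeros of $q$, write $g=e^y|q|$, where $|q|$ now denotes the
singular flat metric of $q$. Thus $y=-\log|q|_g$. In terms of the flat
Laplacian, \eqref{gauss inequality} becomes
\begin{equation}\label{flat gauss}
\Delta y\ge f(y),\qquad f(y):=4\cosh y .
\end{equation}
At a simple zero the flat metric has cone angle $3\pi$, and
$y=-\frac23\log r+O(1)$, where $r$ is the flat distance to the zero. In this
section we study the largest round cone which carries a radial solution of
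$\Delta y=f(y)$ with this singularity and with zero normal derivative on its
boundary.

The substitution $s=r^{4/3}$, $y=-\frac12\log s+\Theta(s)$ turns the radial
equation $(ry')'=rf(y)$ into
\begin{equation}\label{regular ode}
(s\Theta')'=\tfrac98\bigl(e^\Theta+se^{-\Theta}\bigr).
\end{equation}
For each $a\in\reals$ there is a unique solution which is analytic at $s=0$ and
has $\Theta(0)=a$, and it depends analytically on $a$. This follows from the
contraction principle, applied on a small disk to
$$\Theta(s)=a+\tfrac98\,s\int_0^1
\bigl(e^{\Theta(sx)}+sx\,e^{-\Theta(sx)}\bigr)\log(1/x)\,dx .$$
Let $y_a(r)$ be the corresponding radial solution. Its flux $F_a=-ry_a'$
satisfies $F_a(0)=2/3$ and $F_a'=-rf(y_a)\le-4r$. The solution cannot blow up
while $0\le F_a\le2/3$. So $F_a$ has a first zero $R(a)\le1/\sqrt3$, which is
transverse and hence smooth in $a$.

We claim that $R(a)\to0$ as $|a|\to\infty$. Suppose that $R(a)\ge2r_0>0$. The
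function $y_a$ is decreasing and $\int_0^{R(a)}rf(y_a)\,dr=2/3$, so
$|y_a(r_0)|$ is bounded in terms of $r_0$. On $(0,r_0)$ we have
$0\le y_a(r)-y_a(r_0)\le\frac23\log(r_0/r)$. Hence $f(y_a)=O(r^{-2/3})$ and
$\frac23-F_a=O(r^{4/3})$, uniformly in $a$. Therefore
$$a=y_a(r_0)+\tfrac23\log r_0-\int_0^{r_0}\bigl(\tfrac23-F_a\bigr)\frac{dr}r$$
is bounded in terms of $r_0$, which proves the claim.

So $R(a)$ has a maximum. At a value of $a$ where it is attained, put
$$R=R(a),\qquad Y=y_a,\qquad n=\frac{\partial y_a}{\partial a},\qquad
F=-rY',\qquad J=rn' .$$
The function $n$ is analytic in $s$, with $n(0)=1$, and
\begin{equation}\label{system}
\begin{aligned}
F'&=-rf(Y),& F(0)&=\tfrac23,& F(R)&=0,\\
J'&=rf'(Y)\,n,& J(0)&=0,& J(R)&=0 .
\end{aligned}
\end{equation}
The last condition comes from differentiating $F_a(R(a))=0$ at the maximum.

\begin{proposition}[Shape of the model]\label{model}
On $(0,R]$ we have $n>0$ and $0\le n'/n\le1$. Furthermore, for every real
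number $z$,
\begin{equation}\label{tail}
nF+(Y-z)J\le n(R)\,f(z)\,\frac{R^2-r^2}2 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of \ref{model}]
From \eqref{system} one computes
$$\bigl(r^2f(Y)\,n+FJ\bigr)'=2rf(Y)\,n ,$$
and the expression in parentheses tends to $0$ with $r$. At a first zero of $n$
in $(0,R]$ we would therefore have $FJ>0$, whereas $F\ge0$ and $J\le0$ there.
So $n>0$.

Now $J'$ has the sign of the decreasing function $Y$, and $J$ vanishes at both
ends of the interval. Hence $J\ge0$ and $Y(R)<0$. It follows that
$f'(Y)\le2e^Y\le2(R/r)^{2/3}$. Since $(J/n)'=rf'(Y)-r(n'/n)^2\le rf'(Y)$,
integration gives $n'/n\le\frac32R^{2/3}r^{1/3}\le\frac32R<1$.

The left side of \eqref{tail} vanishes at $R$. Because $n'F+Y'J=0$, its
derivative is
$$-rn\bigl(f(Y)+f'(Y)(z-Y)\bigr)\ge-rn\,f(z)\ge-r\,n(R)f(z),$$
by the convexity of $f$. Integrate from $r$ to $R$.
\end{proof}

\begin{proposition}[Size of the model]\label{size}
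$3\pi R^2<3.039$.
\end{proposition}

\begin{proof}[Proof of \ref{size}]
Put $x=(r/R)^{4/3}$, $Y=-\frac12\log x+\theta(x)$ and $b=9R^2/8$. By
\eqref{regular ode}, $\theta$ is a smooth function on $[0,1]$ with
$$(x\theta')'=b\,(e^\theta+xe^{-\theta}),\qquad\theta'(1)=\tfrac12 .$$
We test this equation with the polynomials
$$W=43+9x-6x^2+x^3,\qquad A=9+5x,\qquad B=x(29-9x).$$
They satisfy $W(1)=47$, $W'(1)=0$, $(xW')'=A-B$ and $\int_0^1(A+B)=23$.
Multiplying by $W$ and integrating by parts twice, we get
$$\frac{47}2=\int_0^1(bWe^\theta-A\theta)+\int_0^1(bxWe^{-\theta}+B\theta).$$
For positive $c$ and $A$, the minimum of $ce^\theta-A\theta$ over $\theta$ is
$A-A\log(A/c)$. Using this in both integrals gives
$$23\log b\le\frac12+\int_0^1A\log A+\int_0^1B\log(29-9x)-\int_0^1(A+B)\log W .$$
The first two integrals are
\begin{align*}
\tfrac15\bigl(98\log14-81\log3-\tfrac{115}4\bigr)&<28.1781,\\
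\tfrac1{81}\bigl(\tfrac{24389}6\log29-\tfrac{9400}3\log20-\tfrac{5505}4\bigr)
&<36.1065 .
\end{align*}
For the third, write $W=47-p$, where $p=(1-x)^2(4-x)$ lies in $[0,4]$. Then
$\log W\ge\log47-p/47-p^2/(2\cdot47\cdot43)$. Since $\int(A+B)p=102/5$ and
$\int(A+B)p^2=5743/140$, the third integral is at least
$$23\log47-\frac{102}{5\cdot47}-\frac{5743}{140\cdot4042}>88.1092 .$$
Altogether $23\log b<-23.3246$. So $b<0.36273$, and $3\pi R^2=8\pi b/3<3.039$.
\end{proof}

\section{An estimate for the bending of minimal surfaces}\label{bending section}

The model cone has area $3\pi R^2/2$. We now show that no admissible
differential has more area per zero, however its zeros are arranged.

\begin{theorem}[Zeros limit bending]\label{bending}
Every admissible quadratic differential $q$ satisfies
$$\int_X|q|\le3\pi R^2\,|\chi| .$$
\end{theorem}

The inequality for minimal surfaces stated in the introduction follows from
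this and \ref{size}, after passing to an oriented two-sided cover.

\begin{proof}[Proof of \ref{bending}]
The plan is to integrate \eqref{flat gauss} against a test function, and to
compare the result with the model along each ray from a zero to the boundary of
its Voronoi cell. The rays have different lengths, and nothing is known about
$y$ at their far ends. To allow for this, the test function will depend on $y$
itself.

If $\gauss(q,w)\ge0$ and $0<c<1$, then $\gauss(cq,w+\log c)>0$, so all
differentials near $cq$ are admissible. Differentials with only simple zeros
are dense. We may therefore assume that the zero set $Z$ of $q$ consists of
$2|\chi|$ simple zeros.

We work in the flat metric. Let $y$ be as in \eqref{flat gauss}, and let $d$ be
the distance to $Z$. Extend $Y$ and $n$ to be constant on $[R,\infty)$, and
define
$$v=y-Y(d),\qquad\psi=n(d)\,\eta(v),\qquad\text{where}\quad
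\eta(v)=\frac1{\cosh\bigl(\min(Y(R)+v,\,0)\bigr)} .$$
The function $\eta$ is positive and $C^1$, and its logarithmic derivative
$\gamma$ satisfies $0\le\gamma\le1$.

Near a zero, choose a coordinate $\zeta$ in which $q=\frac94\zeta\,d\zeta^2$.
Then $d^{4/3}=|\zeta|^2$, and both $y$ and $Y(d)$ differ from $-\log|\zeta|$ by
smooth functions of $\zeta$. So $v$ and $n(d)$ are smooth there, and $\psi$ is
a positive Lipschitz function on $X$. Green's formula and \eqref{flat gauss}
give
\begin{equation}\label{green}
\int_X\bigl(\psi f(y)+\nabla\psi\cdot\nabla y\bigr)\le2\pi\sum_{p\in Z}\psi(p).
\end{equation}

For $p\in Z$ and a direction $\alpha\in\reals/3\pi\integers$ at $p$, let
$\rho(p,\alpha)$ be the length of the longest straight segment in that
direction which realizes the distance from its far end to $Z$. Polar
coordinates $0<r<\rho(p,\alpha)$ parametrize $X$ once, up to a set of measure
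zero, and $d=r$ in these coordinates. The angular part of
$\nabla\psi\cdot\nabla y$ is $n\eta\gamma\,(\partial_\alpha y)^2/r^2$, which is
non-negative. Along a ray, with primes denoting derivatives in $r$, put
$$I(\rho)=\int_0^\rho\bigl(\psi f(y)+\psi'y'\bigr)\,r\,dr-\tfrac23\psi(0).$$
Since $2\pi=\frac23\cdot3\pi$, inequality \eqref{green} implies
\begin{equation}\label{sum}
\sum_{p\in Z}\int_0^{3\pi}I(\rho(p,\alpha))\,d\alpha\le0 .
\end{equation}
We claim that on each ray, for $0<\rho\le\rho(p,\alpha)$,
\begin{equation}\label{ray}
I(\rho)\ge4n(R)\,\frac{\rho^2-R^2}2 .
\end{equation}

Suppose first that $\rho\le R$. By \eqref{system},
$(F\psi)'=-\bigl(\psi f(Y)+\psi'Y'\bigr)r$. Hence
$$I(\rho)=-F(\rho)\psi(\rho)
+\int_0^\rho\Bigl(\psi\bigl(f(y)-f(Y)\bigr)+\psi'v'\Bigr)r\,dr .$$
Since $f''\ge4$, we have $f(y)-f(Y)\ge f'(Y)v+2v^2$. Also
$\psi'=n'\eta+n\eta\gamma v'$, and by \eqref{system} again,
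$$r\psi f'(Y)\,v+rn'\eta\,v'=(J\eta v)'-J\eta\gamma\,vv' .$$
Combining these gives
$$I(\rho)\ge-\Bigl[\eta\,(nF-Jv)\Bigr]_{r=\rho}
+\int_0^\rho n\eta\Bigl(2v^2+\gamma\bigl(v'^2-\tfrac{n'}n\,vv'\bigr)\Bigr)r\,dr .$$
By \ref{model}, $v'^2-(n'/n)vv'\ge-v^2/4$, so the integral is non-negative. For
the boundary term, put $z=\min(Y(R)+v(\rho),0)$. At $r=\rho$ we have
$\eta f(z)=4$, and $z-Y(\rho)\le z-Y(R)\le v$. Since $J\ge0$, inequality
\eqref{tail} gives
$$\eta\,(nF-Jv)\le\eta\,\bigl(nF+(Y-z)J\bigr)\le4n(R)\,\frac{R^2-\rho^2}2 .$$
This proves \eqref{ray} for $\rho\le R$.

Suppose now that $\rho>R$. We have just seen that $I(R)\ge0$. For $r\ge R$ the
test function is $\psi=n(R)/\cosh(\min(y,0))$, so $\psi f(y)\ge4n(R)$ and
$\psi'y'\ge0$. Integrating from $R$ to $\rho$ gives \eqref{ray} in this case
too.

Finally, $\sum_p\int\frac12\rho(p,\alpha)^2\,d\alpha$ is the flat area
$\int_X|q|$. So \eqref{sum} and \eqref{ray} yield
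\[
\int_X|q|\le2|\chi|\cdot\frac{3\pi R^2}2 .\qedhere
\]
\end{proof}

\section{Volumes of mapping tori}\label{volume section}

All the ingredients of the main theorem are now in place.

\begin{maintheorem}
Let $S$ be a compact connected surface with $\chi(S)<0$, possibly
non-orientable and possibly with boundary. If $\phi\colon S\to S$ is
pseudo-Anosov with stretch factor $\lambda$, then
$$\vol(M_\phi)<3.039\,|\chi(S)|\log\lambda .$$
\end{maintheorem}

\begin{proof}[Proof of \ref{main}]
By \ref{size}, it is enough to show that
\begin{equation}\label{final}
\vol(M_\phi)\le3\pi R^2\,|\chi(S)|\log\lambda .
\end{equation}
Both sides are multiplied by the same factor when $\phi$ is replaced by a
power, or by a lift to a finite cover. So we may assume that $S$ is oriented,
and that $\phi$ preserves the orientation and each boundary component.

Suppose that $S$ is closed. Let $x_1,x_2$ be the flat coordinates given by the
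invariant measured foliations, and let $X_t$ be the conformal structure of
$e^{2t}dx_1^2+e^{-2t}dx_2^2$. This is the Teichm\"uller axis of $\phi$, a
smooth path which $\phi$ translates by $\log\lambda$. Its velocity $\xi$ is
represented by a Beltrami differential of modulus $1$, so
$\langle q,\xi\rangle\le\int|q|$ for every $q$. By \ref{duality} and
\ref{bending}, $\xi$ has a triple of cost at most $3\pi R^2|\chi(S)|$. Now
\ref{cost} gives \eqref{final}.

If $S$ has boundary, let $S_j$ be the orbifold obtained by replacing each
boundary component with a cone point of order $j$. The mapping torus $O_j$ of
$\phi$ on $S_j$ is the orbifold Dehn filling of $M_\phi$ along $j$ times the
boundary curves of the fiber. By the hyperbolic Dehn surgery theorem
\cite[Chapters 5 and 6]{Notes}, $O_j$ is hyperbolic for large $j$, and
$\vol(O_j)\to\vol(M_\phi)$.

For large $j$ the group $\pi_1(S_j)$ is a cocompact Fuchsian group, so it has a
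torsion-free characteristic subgroup of some finite index $D$. The map $\phi$
lifts to a pseudo-Anosov homeomorphism of the corresponding closed surface,
with the same stretch factor. That surface has Euler characteristic
$D\chi(S_j)$, and the mapping torus of the lift covers $O_j$ with degree $D$.
By the closed case,
$$\vol(O_j)\le3\pi R^2\,|\chi(S_j)|\log\lambda .$$
Letting $j\to\infty$ gives \eqref{final}.
\end{proof}

\begin{remark}
If $\phi$ is reducible, the theorem applies to each pseudo-Anosov component of
a suitable power. The hyperbolic pieces of $M_\phi$ therefore have total volume
at most $3.039\,|\chi(S)|$ times the entropy of the mapping class.
\end{remark}

\section{On the best constant}\label{example section}

The proof of \ref{bending} suggests where to look for a large ratio: the zeros
should be simple, and their Voronoi cells should stay nearly round along the
whole axis. We get such an example from a cone structure on a torus bundle. It
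belongs to the family which contains J{\o}rgensen's fibered orbifolds
\cite{Jor}, and which was studied by Heusener, Porti and Su\'arez \cite{HPS}.

\begin{proof}[Proof of \ref{example}]
The figure eight knot complement is the punctured torus bundle with monodromy
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, whose stretch
factor is $\lambda=(3+\sqrt5)/2$. We recall its description from
\cite[Chapter 4]{Notes}. It is made of two ideal tetrahedra. Shapes $z$ and $w$
in the upper half-plane define a hyperbolic structure, in general incomplete,
when $z(1-z)w(1-w)=1$. The derivatives of the holonomy of the meridian and the
longitude are $w(1-z)$ and $z^2(1-z)^2$. The longitude is the boundary of the
fiber.

For $0\le\alpha\le2\pi/3$, take
$$z(1-z)=e^{i\alpha},\qquad\im z>0,\qquad w=1-\bar z .$$
This is a path of solutions which starts at the complete structure, and along
it the logarithmic holonomy of the longitude is $2i\alpha$. Set
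$\alpha=2\pi/3$. Then $|w(1-z)|=|1-z|^2\ne1$. The completion is therefore a
hyperbolic cone manifold. Its underlying space is the torus bundle, and it has
cone angle $4\pi/3$ along the suspension of the origin.

The triangulation is the layered triangulation of the bundle \cite{FH}, in
which each tetrahedron lies over a lattice parallelogram. The involution $-1$
of the fibers turns each parallelogram about its center. So it preserves each
tetrahedron and exchanges its vertices in pairs. Such a permutation is realized
by an isometry of any ideal tetrahedron, and hence the involution is an
isometry of the cone manifold. The quotient has cone angle $2\pi/3$ along the
suspension of the origin, and cone angle $\pi$ along the suspension of the
three points of order two. It is a hyperbolic orbifold $O$, which fibers over
the circle with fiber $S^2(2,2,2,3)$, of Euler characteristic $-1/6$.

The two tetrahedra are mirror images, so $\vol(O)$ is the volume of one of
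them. Its dihedral angles are the angles of the triangle $0,1,z$. From
$\arg z+\arg(1-z)=2\pi/3$, $|z||1-z|=1$ and the law of sines, these are
$$\beta,\quad\frac\pi6-\frac\beta2,\quad\frac{5\pi}6-\frac\beta2,
\qquad\text{where}\quad\beta=\arccos\frac{\sqrt{21}-1}4\approx0.46092 .$$
Using the Lobachevsky function
$$\Lambda(x)=-\int_0^x\log|2\sin t|\,dt
=x-x\log2x+\frac{x^3}{18}+\frac{x^5}{900}+\frac{x^7}{19845}+\cdots,$$
we find, to five decimal places,
\begin{align*}
\vol(O)&=\Lambda(\beta)+\Lambda\bigl(\tfrac\pi6-\tfrac\beta2\bigr)
-\Lambda\bigl(\tfrac\pi6+\tfrac\beta2\bigr)\\
&\approx0.50389+0.45107-0.46834=0.48662 .
\end{align*}

As in \S\ref{volume section}, the monodromy lifts to a pseudo-Anosov
homeomorphism $\phi$ of a closed oriented surface $S$ which regularly covers
$S^2(2,2,2,3)$. Since $\log\lambda\approx0.96242$,
\[
\frac{\vol(M_\phi)}{|\chi(S)|\log\lambda}=\frac{6\vol(O)}{\log\lambda}
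\approx3.0337>3.033 .\qedhere
\]
\end{proof}

The same example separates Theorem~\ref{main} from the bounds which pass
through the Weil--Petersson metric. Normalize that metric to be dual to the
norm $(\int|q|_h^2\,dA_h)^{1/2}$, and let $\lwp(\phi)$ be the translation
length of $\phi$. Cauchy--Schwarz gives
$\lwp(\phi)\le\sqrt{2\pi|\chi|}\,\log\lambda$. So an inequality
\begin{equation}\label{wp inequality}
\vol(M_\phi)\le c\,\sqrt{2\pi|\chi|}\;\lwp(\phi)
\end{equation}
yields an entropy bound with constant $2\pi c$.

\begin{proposition}[Weil--Petersson bounds stop short]\label{wp}
If \eqref{wp inequality} holds for all pseudo-Anosov homeomorphisms of closed
oriented surfaces, then $2\pi c>3.05$.
\end{proposition}

\begin{proof}[Proof of \ref{wp}]
Take $\phi$ as in the example, and consider a point of its Teichm\"uller axis.
The surface there covers $T^2/{\pm1}$, for a flat torus $T^2$ of unit area. The
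hyperbolic metric induces on $T^2$ a metric with one cone point and with area
$2\pi/3$. Let $u$ be its density with respect to the flat metric, scaled so
that $\int u=1$. Then
$$\Delta\log u=\tfrac{4\pi}3(u-\delta_0).$$
The velocity of the axis is invariant by the deck group, and the invariant
quadratic differentials are the multiples of the one coming from the flat
structure. The Weil--Petersson speed is therefore
$$\sqrt{\frac{2\pi|\chi|}{1+Q}},\qquad\text{where}\quad
Q=\int\frac1u-1=\int\frac{(u-1)^2}u .$$
The dual lattice of $T^2$ has a non-zero vector $\omega$ with
$|\omega|^2\le2/\sqrt3$. Test the equation for $u$ against
$\cos(2\pi\,\omega\cdot x)$, and use Cauchy--Schwarz together with
$(\log u)^2\le(u-1)^2/u$. This gives
$$1=\int\bigl(u-1+3\pi|\omega|^2\log u\bigr)\cos(2\pi\,\omega\cdot x)
\le(1+\pi\sqrt6)\sqrt Q .$$
So $Q>0.013$ along the whole axis, and $2\pi c>3.033\sqrt{1.013}>3.05$.
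\end{proof}

We have proven that
$$3.033<\frac{6\vol(O)}{\log\frac{3+\sqrt5}2}\le C_*\le3\pi R^2<3.039 .$$
Our conjecture is that the second of these inequalities is an equality. The
upper bound treats each fiber separately and compares each Voronoi cell with a
round cone. To close the remaining gap, one would presumably have to use the
facts that round cones do not tile, and that the cells must change shape from
one fiber to the next.

\end{document}
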